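\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Cr}{\mathcal{C}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\hyp}{\operatorname{hyp}}

\begin{document}

\title[Two Closed Reeb Orbits on Lens Spaces]
{Equivariant Generating Functions and Two Closed Reeb Orbits on Lens Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Reeb flow on a standard lens space $S^{2n-1}/\Z_k$ has at least two simple closed orbits, provided that some non-trivial element of $\Z_k$ has age at most $1/(2n+1)$. No convexity, non-degeneracy or index condition is imposed on the flow. In each dimension the hypothesis holds for almost all lens spaces of large prime order. The proof uses the torsion in the equivariant homology of generating functions, whose free part is responsible for orderability.
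\end{abstract}

\maketitle

\section{Introduction}

Contact forms for the standard contact structure on $S^{2n-1}$, $n\geq2$, correspond to smooth star-shaped hypersurfaces in $\C^n$, and their simple closed Reeb orbits correspond to closed characteristics. Rabinowitz \cite{R} proved that there is always one such orbit. An irrational ellipsoid has exactly $n$, and the \textit{multiplicity conjecture} predicts that there are never fewer.

In dimension three the conjecture is a theorem \cite{CH,GHHM}. In higher dimensions the known lower bounds make assumptions on the flow. There are $n$ orbits on symmetric convex hypersurfaces \cite{LLZ} and, by a recent theorem of \c{C}ineli, Ginzburg and G\"urel \cite{CGG}, on all dynamically convex ones. For non-degenerate flows there are two orbits (see \cite{AGKM}), and there are $n$ under mild index conditions \cite{DLLW,AM}. Without such assumptions it is not known whether a second orbit exists, even on $S^5$; see \cite{ALM,CGG}.

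The same question can be asked for the lens space $L=L_k^{2n-1}(m_1,\dots,m_n)$. This is the quotient of the sphere by the group $\Z_k$ generated by the diagonal matrix with entries $e^{2\pi im_j/k}$, where the $m_j$ are prime to $k$. Irrational ellipsoids again give Reeb flows with exactly $n$ simple closed orbits. The lower bounds in the literature again assume some form of convexity or non-degeneracy (see \cite{ALM,AM} and the references there).

Lens spaces are known to be more rigid than spheres. The sphere is not orderable in the sense of Eliashberg and Polterovich \cite{EP,EKP}, whereas lens spaces are. This was proved by Milin \cite{Mi}, and by Sandon \cite{S} by means of the equivariant homology of generating functions. In this article we show that the additional rigidity forces a second closed orbit.

If $g\in U(n)$ has eigenvalues $e^{2\pi i\alpha_1},\dots,e^{2\pi i\alpha_n}$ with $0\leq\alpha_j<1$, its \textit{age} is
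$$\age(g)=\alpha_1+\dots+\alpha_n .$$

\begin{thm}\label{main}
Suppose that the group defining the lens space $L$ contains an element $g\neq1$ with $\age(g)\leq\frac1{2n+1}$. Then every contact form for the standard contact structure on $L$ has at least two simple closed Reeb orbits.
\end{thm}

The hypothesis concerns only the manifold, and it is satisfied by most lens spaces.

\begin{cor}\label{most}
Every Reeb flow on $L_k^{2n-1}(m_1,\dots,m_n)$ has at least two simple closed orbits in each of the following cases.
\begin{enumerate}
\item The $m_j$ are positive and $k\geq(2n+1)(m_1+\dots+m_n)$.
\item There is no relation $\sum b_jm_j\equiv0\pmod k$ with integers $b_j$ such that $0<\max|b_j|\leq R_n$, where $R_n$ depends only on $n$.
\end{enumerate}
For fixed $n$ and prime $k$, condition (2) holds for all but a fraction $O(1/k)$ of the weight vectors.
\end{cor}

We will deduce Theorem \ref{main} from the corresponding statement for hypersurfaces.

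\begin{thm}\label{hyper}
Let $g\in U(n)$ generate a non-trivial finite group acting freely on $S^{2n-1}$, and suppose that $\age(g)\leq\frac1{2n+1}$. Then every $g$-invariant smooth star-shaped hypersurface in $\C^n$ carries at least two closed characteristics.
\end{thm}

This applies, for instance, to every star-shaped hypersurface that is invariant under $z\mapsto e^{2\pi i/k}z$ for some $k\geq n(2n+1)$. To our knowledge these are the first multiplicity results on lens spaces of dimension at least five that hold for all contact forms. They fall short of the conjectured bound $n$, and they do not cover the sphere or real projective space.

The difficulty is that the iterates of a single degenerate orbit may have large local homology groups which cancel each other, so that counting indices gives no contradiction. We rule out such cancellations in one free homotopy class. Let $p$ be a prime dividing the order of $g$. The $\Z_p$-equivariant cohomology attached to a generating function is a module over a polynomial ring $\F_p[v]$. Its free part is described by the non-linear Maslov index \cite{Gi,GKPS}, and its torsion records cancellations between orbits.

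Taking $p$-th iterates sends $p$ homotopy classes to one. By Smith theory their torsion adds up in that class, and so the torsion in the class of $g$ accumulates without ever being returned. If there is only one orbit, the total amount of torsion is bounded. Hence the class of $g$ has none. When $g$ has small age, this determines the rotation numbers of the orbit up to a small error. The orbit must then be a symplectically degenerate maximum, and this is known to force infinitely many orbits \cite{GHHM}.

Playing the Smith inequality against a bound on the length of bars is Shelukhin's strategy for the Hofer--Zehnder conjecture \cite{Sh}. It was carried out with generating functions by Allais \cite{Al}, and applied to dynamically convex Reeb flows in \cite{CGG}. Our bound on the torsion is a version of the argument of Kislev and Shelukhin \cite{KS}, and it uses Givental's join construction \cite{Gi}. The dichotomy in the last step is modelled on the three-dimensional argument of \cite{GHHM}.

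Section \ref{gf} introduces the generating functions and their equivariant cohomology. Section \ref{tors} studies the torsion for an arbitrary invariant flow: we prove a Smith inequality in \ref{smith} and uniform bounds in \ref{bounds}. In Section \ref{calc} we assume that there is only one closed characteristic. We describe its local cohomology in \ref{local}, show in \ref{perfect} that there are no cancellations in the class of $g$, estimate the return map in \ref{return}, and prove the theorems in \ref{end}.

\section{Generating Functions for Twisted Loops}\label{gf}

Let $H:\C^n\to\R$ be homogeneous of degree two, smooth and positive away from the origin. Fix $c_0>0$ with $H\geq\frac{c_0}2|z|^2$, and let $\phi_t$ be the flow of $\dot z=i\nabla H(z)$. The closed characteristics of $\Sigma=\{H=1\}$ are the closed orbits of $\phi_t$ on $\Sigma$.

Let $G\subset U(n)$ be a non-trivial finite cyclic group which acts freely on the sphere and preserves $H$. We fix a prime $p$ dividing $|G|$ and denote by $C\subset G$ the subgroup of order $p$. Until \ref{end}, cohomology has coefficients in $\F=\F_p$. The ring $\Lambda=H^*(BC)$ is a free module over $\F[v]$ with generators in degrees $0$ and $1$, where $v$ is the Euler class of a faithful character of $C$.

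\subsection{The dual action and its reduction}

Let $h\in U(n)$ commute with $G$, and let $a:[0,N]\to\R$ be a step function. On $\Hi=L^2([0,N],\C^n)$ consider the self-adjoint operator $D=-i\,d/ds$ with boundary condition $z(N)=hz(0)$. Choose $K>0$ such that $D+K$ is invertible and $H_a=aH+\frac K2|z|^2$ is uniformly convex for all the values of $a$ under consideration. Writing $H_a^*$ for the Legendre transform, we set
\begin{equation}\label{dual}
F(w)=\int_0^NH^*_{a(s)}\big(w(s)\big)\,ds-\tfrac12\big\langle(D+K)^{-1}w,w\big\rangle .
\end{equation}
This is Clarke's dual action, in the form used for star-shaped hypersurfaces in \cite{BLMR,V}. It is $G$-invariant, homogeneous of degree two, and non-increasing in $a$.

A point $w$ is critical exactly when $z=(D+K)^{-1}w$ solves $\dot z=ia\nabla H(z)$. Thus the non-zero critical points correspond to the solutions $z\neq0$ of $\phi_t(z)=hz$, where $t=\int a$. If there is such a solution, we say that $t$ is \textit{critical} for $h$. We write $F^h_t$, or just $F_t$, when $N=1$ and $a\equiv t$.

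Let $E$ be the span of the eigenfunctions of $D$ with eigenvalue in a large bounded interval. Since $(D+K)^{-1}$ is compact, $F$ is uniformly convex in the directions of $E^\perp$. We put
$$f(e)=\min F(e+E^\perp),\qquad e\in E .$$
This finite-dimensional function plays the role of a generating function. Its properties are standard (see \cite{EH,V}). The minimizer is unique and continuous, so $f$ inherits the symmetries of $F$. The function $f$ is $C^1$, also in the values of $a$, and it has the same critical points as $F$. For constant $a$ it is smooth near its non-zero critical points, by the implicit function theorem in the space of continuous loops. At these points its Hessian has the same index and nullity as the second variation of $F$.

For a homogeneous function $F$ we write $A(F)=\{F<0\}$. The projection $A(F)\to A(f)$ has convex fibers and a section, so it is an equivariant homotopy equivalence. The same reduction applies to direct sums of functions (\ref{dual}), and to their perturbations by quadratic forms of finite rank.

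\subsection{Equivariant cohomology}

We consider the graded $\F[v]$-module
$$M(F)=H^*_C\big(\Hi,A(F)\big)$$
and its torsion submodule $T(F)$. An inequality $F'\leq F$ gives a restriction map $M(F')\to M(F)$. The group $C$ acts freely on $A(F)$, and $v$ is nilpotent on $H^*(A(F)/C)$ because of the reduction. By the exact sequence of the pair, up to a shift in degree,
\begin{equation}\label{T}
T(F)=\operatorname{coker}\big(\Lambda\to H^*(A(F)/C)\big),\qquad
M(F)/T(F)=\ker\big(\Lambda\to H^*(A(F)/C)\big)\neq0 .
\end{equation}
We denote by $I(F)$ the rank of the map $\Lambda\to H^*(A(F)/C)$, and we put $\beta(F)=\dim T(F)$. If $F$ is a non-degenerate quadratic form, then $\beta(F)=0$ and $I(F)$ is its Morse index.

\begin{lemma}\label{join}
Let $F$ and $F'$ be continuous and homogeneous of degree two on $\Hi$ and $\Hi'$. The inclusion of $A(F\oplus F')$ in $\big(A(F)\times\Hi'\big)\cup\big(\Hi\times A(F')\big)$ is an equivariant homotopy equivalence.
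\end{lemma}

\begin{proof}
Put $F_-=\max(-F,0)$ and define $F'_-$ similarly. For $\lambda\in[0,1]$, multiply $w$ by $\sqrt{1-\lambda+\lambda F_-(w)}$ and $w'$ by $\sqrt{1-\lambda+\lambda F'_-(w')}$. The value of $F\oplus F'$ becomes $(1-\lambda)(F+F')-\lambda\big((F_-)^2+(F'_-)^2\big)$. This homotopy preserves both sets, and at $\lambda=1$ it maps the larger one into the smaller one.
\end{proof}

Let $Z$ be a representation of $C$ of complex dimension $c$ without fixed vectors. By the lemma and the Thom isomorphism, both $M(F\oplus-|\zeta|^2)$ and $M(F\oplus|\zeta|^2)$, $\zeta\in Z$, are copies of $M(F)$. Under these identifications,
\begin{equation}\label{euler}
M(F\oplus-|\zeta|^2)\longrightarrow M(F\oplus|\zeta|^2)\quad\text{is multiplication by a non-zero multiple of }v^c .
\end{equation}

\begin{lemma}\label{inv}
\begin{enumerate}
\item Along a path of step functions whose integrals are not critical, the sets $A(F)$ have constant equivariant homotopy type. The resulting isomorphisms commute with the restriction maps between two such paths $a\leq a'$.
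\item Increasing $K$ changes $F$ only by adding a non-degenerate Hermitian form of finite index in new variables, and then minimizing over convex directions. These operations do not depend on $a$ and commute with $G$ and with translations in $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), Euler's identity shows that $0$ is a regular value of every reduced function on the unit sphere $S(E)$. So the inclusion of each $A(F)$ in the total space of the family is an equivariant homotopy equivalence.

For (2) let $K'=K+\kappa$. The function associated with $K'$ is the minimum over $w$ of
$$\int H_a^*(w)+\frac{\|w'-w\|^2}{2\kappa}-\tfrac12\big\langle(D+K')^{-1}w',w'\big\rangle .$$
Completing the square in $w'$ turns this into $F(w)+\frac12\langle B\zeta,\zeta\rangle$, with $B=\kappa^{-1}(D+K)(D+K')^{-1}$ and $\zeta=w'-\kappa^{-1}B^{-1}w$.
\end{proof}

Rescaling $s$ replaces $(N,a,K)$ by $(1,Na,NK)$. Hence, for non-critical $t=\int a$, the module $M(F)$ depends only on $h$ and $t$, up to an even shift. We write $\beta_h(t)=\beta(F^h_t)$. This is a finite number.

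\begin{lemma}\label{growth}
Let $h\in G$, $h\neq1$. Then $I(F^h_t)-I(F^h_0)\to\infty$ as $t\to\infty$. In particular some closed characteristic is invariant under $h$.
\end{lemma}

\begin{proof}
The function $F^h_t$ is bounded above by the quadratic form obtained from $\frac{c_0}2|z|^2$ in place of $H$. The negative space of this form is spanned by the eigenfunctions of $D$ with eigenvalue in $(-K,c_0t)$. This proves the first claim. By Lemma \ref{inv} some $t>0$ is then critical for $h$.
\end{proof}

\section{The Torsion of Equivariant Cohomology}\label{tors}

\subsection{A Smith inequality}\label{smith}

\begin{prop}\label{smithprop}
If $h\in G$ and $pt$ is not critical for $h^p$, then
$$\beta_{h^p}(pt)\;\geq\;\sum_{c\in C}\beta_{ch}(t).$$
\end{prop}

\begin{proof}
Take $N=p$, $a\equiv t$ and boundary condition $h^p$, and extend $w$ by $w(s+p)=h^pw(s)$. The map $(\rho w)(s)=h^{-1}w(s+1)$ preserves $F$, commutes with $C$ and satisfies $\rho^p=1$. It acts on the lens space $X=S(E)/C$ and on $Y=(S(E)\cap\{f\leq0\})/C$. The latter is a compact $C^1$ manifold with boundary, homotopy equivalent to $A(F)/C$. The map $\Lambda\to H^*(X)$ is onto, so (\ref{T}) and the exact sequence of the pair give
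\begin{equation}\label{count}
\dim H^*(Y)+\dim H^*(X,Y)=\dim_\R E+2\beta(F).
\end{equation}

For $c\in C$ let $E_c=\{e\in E:\rho e=ce\}$. All the weights of $C$ on $E$ are faithful, so $E=\bigoplus_cE_c$. The fixed set of $\rho$ in $X$ is the disjoint union of the spaces $S(E_c)/C$. Elements of $E_c$ satisfy $w(s+1)=ch\,w(s)$. By uniqueness of minimizers, $f|_{E_c}$ is $p$ times the reduction of $F^{ch}_t$.

Smith's inequality \cite[III.7.9]{Br} says that passing to the fixed set does not increase $\dim H^*(Y)$ or $\dim H^*(X,Y)$. We add these two inequalities and apply (\ref{count}) to $E$ and to each $E_c$. The terms $\dim_\R E=\sum_c\dim_\R E_c$ cancel, and the result follows.
\end{proof}

\subsection{Uniform bounds}\label{bounds}

Let $o(F)$ be the smallest integer $j\geq0$ such that $v^jT(F)=0$, or $\infty$ if there is none.

\begin{lemma}\label{rank}
If $F'-F$ is a $C$-invariant Hermitian form of complex rank $c$, then $o(F')\leq o(F)+c$.
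\end{lemma}

\begin{proof}
We may treat the positive and negative parts of the form in turn. So it suffices to show that $o(F)$ and $o(F')$ differ by at most $c$ when $F'=F+\frac12|\pi w|^2$, for an equivariant linear map $\pi:\Hi\to Z$ with $\dim_\C Z=c$. Since $|\pi w|^2\leq2|\zeta|^2+2|\zeta+\pi w|^2$, on $\Hi\times Z$ we have
$$F'+|\zeta|^2\;\geq\;F+|\zeta|^2\;\geq\;F'-|\zeta+\pi w|^2\;\geq\;F-|\zeta+\pi w|^2 .$$
The modules of these four functions are copies of $M(F')$, $M(F)$, $M(F')$ and $M(F)$. Use the homotopy $(w,\zeta)\mapsto(w,\zeta+\lambda\pi w)$, $\lambda\in[0,1]$. It identifies the composition of two consecutive restriction maps with the map (\ref{euler}). Thus multiplication by $v^c$ on each of $M(F)$ and $M(F')$ factors through the other module.
\end{proof}

\begin{lemma}\label{sum}
Let $F$ and $F'$ be functions (\ref{dual}) with non-critical integrals. Then $o(F)\leq2\,o(F\oplus F')$.
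\end{lemma}

\begin{proof}
Let $Y$ be the product of the pairs $(\Hi,A(F))$ and $(\Hi',A(F'))$. Its $C\times C$-equivariant cohomology is $M(F)\otimes_\F M(F')$. Let $C\times C$ act on $S^1$ through the character with Euler class $v\otimes1-1\otimes v$, whose kernel is the diagonal. Put $Q=H^*_{C\times C}(Y\times S^1)$.

By the Gysin sequence, $M(F)\otimes_{\F[v]}M(F')$ embeds in $Q$. By (\ref{T}) the module $M(F')$ has a non-zero free summand. Hence $M(F)$ embeds in $Q$.

The Borel construction of $Y\times S^1$ also fibers over the circle $S^1/C$. By Lemma \ref{join} the fiber has cohomology $M''=M(F\oplus F')$. If $\omega$ denotes the monodromy, the Wang sequence exhibits $Q$ as an extension of $\ker(1-\omega)$ by $\operatorname{coker}(1-\omega)$. Now $\omega$ acts trivially on $M''/T(F\oplus F')\subset\Lambda$, so the image of $1-\omega$ is torsion. Therefore the torsion of both the kernel and the cokernel is killed by $v^{o(F\oplus F')}$. The torsion of $Q$ is killed by the square of this element.
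\end{proof}

\begin{prop}\label{order}
If $t$ is not critical for $h\in G$, then $o(F^h_t)\leq4n$.
\end{prop}

\begin{proof}
Let $F=F^h_t$ and $F'=F^{h^{-1}}_{-t}$, and regard $F'$ as defined on the interval $[1,2]$. Let $F''$ be the function (\ref{dual}) on $[0,2]$ with boundary condition $-1$, and with $a=t$ on $[0,1]$ and $a=-t$ on $[1,2]$.

The functions $F''$ and $F\oplus F'$ differ only in the boundary conditions of $D$. The difference of the two resolvents takes values in the space of solutions of $(D+K)z=0$ on the two subintervals, which has complex dimension $2n$. The integral of $\lambda a$ is zero for all $\lambda\in[0,1]$, and zero is not critical for $-1$. By Lemma \ref{inv}, $M(F'')$ is therefore the module of a quadratic form, and $o(F'')=0$. Lemmas \ref{rank} and \ref{sum} now give $o(F)\leq4n$.
\end{proof}

\begin{prop}\label{bars}
There is a constant $t_0$ with the following property. If $h\in G$, if $t$ and $t'$ are not critical for $h$, and if $t'>t+t_0$, then the restriction $T(F^h_{t'})\to T(F^h_t)$ is zero. Consequently
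\begin{equation}\label{window}
\beta_h(t)\leq\dim H^*\big(A(F^h_{t'})/C,\,A(F^h_t)/C\big).
\end{equation}
\end{prop}

\begin{proof}
Put $c=4n$, $\Omega=2\pi(c+1)$, $t_0=\Omega/c_0$ and $\kappa=c_0(t'-t)>\Omega$. By Lemma \ref{inv} we may work on $[0,2]$ with the functions $F$ and $F'$ associated with the following step functions. Both equal $t$ on $[0,1]$, and on $[1,2]$ they equal $0$ and $t'-t$ respectively. Denote by $\|w\|_*$ the norm of $w|_{[1,2]}$. Then
\begin{equation}\label{drop}
F(w)-F'(w)\geq\frac{\kappa}{2K(K+\kappa)}\,\|w\|_*^2 .
\end{equation}

Fix an eigenvector $e_1\in\C^n$ of $G$. Let $V$ be the space of functions which vanish on $[0,1]$ and equal $\sum_{j=1}^{c+1}z_je^{2\pi ijs}e_1$ on $[1,2]$, with $\sum z_j=0$. It has complex dimension $c$ and lies in the domain of $D$. For $z\in V$ we have $\|Dz\|^2\leq\Omega\langle Dz,z\rangle$. Put $Z=(D+K)V$. For $\zeta=(D+K)z\in Z$ and any $w$,
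$$F(w+\zeta)=F(w)+\tfrac1K\langle Dz,w\rangle+q(\zeta),\qquad 2Kq(\zeta)=\langle Dz,\zeta\rangle\geq\Big(1+\frac K\Omega\Big)\|Dz\|^2 .$$
So $q$ is positive definite, $\Hi=Y\oplus Z$ with $Y=(DV)^\perp$, and $F=F|_Y\oplus q$.

If $w=y+\zeta$ with $y\in Y$, then $2Kq(\zeta)=\langle Dz,w\rangle\leq\|Dz\|\,\|w\|_*$. Combining this with the previous inequality gives
$$q(\zeta)\leq\frac{\Omega}{2K(K+\Omega)}\,\|w\|_*^2 .$$
Since $\kappa>\Omega$, (\ref{drop}) shows that for some $\lambda>0$
$$F'\;\leq\;F|_Y\oplus(-\lambda q)\;\leq\;F|_Y\oplus q=F .$$
By (\ref{euler}), the restriction $M(F')\to M(F)$ is a module map to a copy of $M(F)$ followed by multiplication by $v^c$. It kills torsion by Proposition \ref{order}.

In view of (\ref{T}), this means that $H^*(A(F')/C)$ and $\Lambda$ have the same image in $H^*(A(F)/C)$. The exact sequence of the pair then gives (\ref{window}).
\end{proof}

\section{Calculations for a Single Orbit and the Multiplicity Theorem}\label{calc}

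Let $g$ be as in Theorem \ref{hyper}, let $G=\langle g\rangle$ have order $k$, and put $\delta=\age(g)\leq\frac1{2n+1}$. By Lemma \ref{growth} there is a closed characteristic. We assume, for a contradiction, that there is \textit{exactly one}, denoted by $x$.

The group $G$ acts freely on $x$ by rotations. After rescaling $H$ we may assume that $x$ has minimal period $k$ and that $x(t+1)=h_0x(t)$ for a generator $h_0$ of $G$. The positive critical values for $h\in G$ are then the integers $\ell$ with $h_0^\ell=h$. We call them the \textit{levels} of $h$. The levels of $g$ form one residue class modulo $k$, and they are prime to $k$.

Let $\Phi_t=d\phi_t(x(0))$. The map $h_0^{-1}\Phi_1$ fixes $x(0)$ and $\dot x(0)$. We denote by $P$ its restriction to the symplectic complement of these two vectors. Thus $P^k$ is the linearized return map of $x$.

\subsection{Local cohomology and index}\label{local}

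Let $\ell$ be a level of $h$, and let $w_\ell$ be the critical point of $F^h_\ell$ given by $s\mapsto x(\ell s)$. Denote by $\iota(\ell)$ its Morse index and by $\iota_0$ the index of the Hermitian form $F^h_0$, which is even. The symmetry $(\gamma w)(s)=h_0^{-1}w(s+1/\ell)$ has order $\ell$ and fixes $w_\ell$. It acts on
$$\Cr^*(\ell)=\varinjlim_{U\ni w_\ell}H^*\big(U,\,U\cap A(F^h_\ell)\big).$$
The direct limit is taken over the neighborhoods of $w_\ell$. By Lemma \ref{inv}(2), a change of $K$ shifts $\iota_0$, $\iota(\ell)$ and the grading of $\Cr^*(\ell)$ by the same even number, and has no other effect.

The reduced functions $f_t$ satisfy $\partial_tf_t<0$ on $S(E)$. So, for $t$ in a given range, the sets $\{f_t<0\}$ are the sublevel sets of the function $\tau$ defined by $f_{\tau(e)}(e)=0$. This function is invariant under translations in $s$, and its critical set at the value $\ell$ is a single circle.

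On a slice transverse to this circle we apply the equivariant splitting lemma \cite{GM,Ch}. It writes $\tau-\ell$ as the sum of a non-degenerate quadratic form and a germ $\psi_\ell$ on $\ker(P^\ell-1)$ with an isolated critical point. Let $N^-$ be the negative space of the quadratic form, of dimension $\iota(\ell)$. Then
\begin{equation}\label{split}
\Cr^*(\ell)=H^{\iota(\ell)}(N^-,N^-\setminus0)\otimes C^*(\psi_\ell)
\end{equation}
as graded $\gamma$-modules. Here $C^*(\psi_\ell)$ is the critical cohomology of the germ. It is finite-dimensional and lies in degrees between $0$ and $2n-2$. It is non-zero in degree $0$ if and only if $\psi_\ell$ has a local minimum, and in that case it is $\F$ with the trivial action. By (\ref{split}), having a local minimum does not depend on the choices made.

If $d$ divides $\ell$, the fixed space of $\gamma^d$ consists of the loops with $w(s+d/\ell)=h_0^dw(s)$. The restriction of our function to it is a model for the level $d$, for which
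\begin{equation}\label{restrict}
\psi_d=\psi_\ell|_{\ker(P^d-1)} .
\end{equation}
Let $q$ be a common multiple of the orders of the roots of unity in the spectrum of $P$. The next lemma is the classical argument of Gromoll and Meyer \cite{GM}.

\begin{lemma}\label{GM}
\begin{enumerate}
\item The dimension of $\Cr^*(\ell)$ is bounded independently of $\ell$.
\item If $j$ is prime to $2q$, then $\Cr^*(j\ell)^\gamma$ and $\Cr^*(\ell)^\gamma$ agree up to an even shift.
\end{enumerate}
\end{lemma}

\begin{proof}
For $d=\gcd(\ell,q)$ we have $\ker(P^\ell-1)=\ker(P^d-1)$. So $\dim\Cr^*(\ell)=\dim\Cr^*(d)$ by (\ref{split}) and (\ref{restrict}), which proves (1).

In (2) the two germs also coincide. The negative space at level $j\ell$ is the sum of that at level $\ell$ and a space on which $\gamma^\ell$ has odd order and no fixed vector. On the latter space $\gamma$ has no eigenvalue $\pm1$. Hence this space has even dimension and $\gamma$ preserves its orientation.
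\end{proof}

We next recall some facts about indices (see \cite{L}). For $\tilde M\in\widetilde{Sp}(2d)$ lying over $M$, let $\hat\mu(\tilde M)$ be the mean index and $\mu_-(\tilde M)$ the lower semicontinuous Conley--Zehnder index. Let $e^{2\pi i\theta_r}$ be the eigenvalues of $M$ of the first kind on the unit circle, with $\pm1$ counted with half their multiplicity. Let $2\hyp(M)$ be the number of eigenvalues off the circle. On the generalized eigenspace of $1$ write $M=e^{iS}$, with $S$ symmetric and $iS$ nilpotent, and let $e(M)$ be the number of positive eigenvalues of $S$. Then
\begin{equation}\label{CZ}
\mu_-(\tilde M)=\hat\mu(\tilde M)-d+\sigma(M),\qquad\sigma(M)=2\sum_r\{-\theta_r\}+\hyp(M)+e(M),
\end{equation}
where $\{\cdot\}$ denotes the fractional part.

The angles of $M^\ell$ are the $\ell\theta_r$. If $\hyp(M)=0$, then $\hat\mu(\tilde M)\equiv2\sum\theta_r\pmod2$. By the Jordan decomposition, $e(M^\ell)$ is a sum of non-negative integers, independent of $\ell$, attached to the eigenvalues $\lambda$ of $M$ with $\lambda^\ell=1$. From now on the $\theta_r$ are the angles of $P$.

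\begin{lemma}\label{index}
Let $k\Delta$ be the mean index of $x$. For every level $\ell$ of $h$,
$$\iota(\ell)-\iota_0=\ell\Delta-2\age(h)+\sigma(P^\ell).$$
If $\hyp(P)=0$ and $e(P^\ell)=0$, then $\iota(\ell)$ is even.
\end{lemma}

\begin{proof}
Choose a lift $\tilde h_0$ of $h_0$ to the universal cover of $U(n)$, and put $\tilde h=\tilde h_0^\ell$ and $\tilde M=\tilde h_0^{-1}\Phi_1$. Then $\tilde h^{-1}\Phi_\ell=\tilde M^\ell$. Taking $\ell=k$ shows that $\Delta=\hat\mu(\tilde M)+\hat\mu(\tilde h_0)$.

The difference $\iota(\ell)-\iota_0$ is computed by the spectral flow of $D-\lambda\ell H''(x(\ell s))$, $\lambda\in[0,1]$. It therefore equals $\mu_-(\tilde M^\ell)-\mu_-(\tilde h^{-1})$. This is the usual relation between the Morse and Conley--Zehnder indices \cite{V,L}, after a unitary change of frame along $\tilde h$ which makes the boundary condition periodic. The formula now follows from (\ref{CZ}), because $\sigma(h^{-1})=2\age(h)$.

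If $\hyp(P)=0$, then $\ell\Delta\equiv2\ell\sum\theta_r+2\age(h)\pmod2$. This gives the statement about parity.
\end{proof}

\subsection{Absence of cancellations in the class of $g$}\label{perfect}

\begin{lemma}\label{rare}
Every arithmetic progression of levels of $g$ contains arbitrarily large levels $\ell$ such that $\beta_g$ vanishes on both sides of $\ell$.
\end{lemma}

\begin{proof}
Let $\ell$ be a level of any $h\in G$. By Morse theory, the relative cohomology of the spaces $A(F^h_t)/C$ across $\ell$ is that of a bundle of pairs over a circle, whose fiber has cohomology $\Cr^*(\ell)$. Its dimension is at most $2\dim\Cr^*(\ell)$. By Lemma \ref{GM}(1) and (\ref{window}), the function $B(t)=\sum_{h\in G}\beta_h(t)$ is therefore bounded on the positive irrational numbers.

The homomorphism $h\mapsto h^p$ has kernel $C$, and its image does not contain the generator $g$. Summing Proposition \ref{smithprop} over this image, we get
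$$B(pt)\;\geq\;B(t)+\beta_g(pt).$$
Hence $\sum_{b\geq1}\beta_g(p^bt)\leq\sup B$. Integration over $t\in[1,p]$ shows that
$$p^{-b}\int_{p^b}^{p^{b+1}}\beta_g(t)\,dt\longrightarrow0\qquad\text{as }b\to\infty .$$
The function $\beta_g$ is constant between consecutive levels of $g$. So it is non-zero on only $o(p^b)$ of these intervals inside $[p^b,p^{b+1}]$, and the lemma follows.
\end{proof}

We say that a level $\ell$ of $g$ is \textit{visible} if $\Cr^*(\ell)^\gamma\neq0$.

\begin{prop}\label{perfprop}
There are infinitely many visible levels $\ell_0<\ell_1<\cdots$ of $g$. The space $\Cr^*(\ell_j)^\gamma$ is one-dimensional and lies in degree $\iota_0+2j$.
\end{prop}

\begin{proof}
Write $A_t=A(F^g_t)$. The circle $S^1=\R/k\Z$ acts on $A_t$ by translations in $s$. Translation by $1$ acts as $g$, so $C$ is a subgroup of this circle. The Leray--Hirsch theorem for $BC\to BS^1$ gives
$$H^*(A_t/C)=H^*_{S^1}(A_t)\otimes H^*(S^1).$$
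Hence $\beta_g(t)=0$ if and only if the map $H^*(BS^1)=\F[v]\to H^*_{S^1}(A_t)$ is onto.

The stabilizer of $w_\ell$ in $S^1$ is generated by $\gamma^k$. Since $\ell$ is prime to $k$, this is the group generated by $\gamma$, and its order is prime to $p$. So, for $t_-<\ell<t_+$ close to $\ell$,
\begin{equation}\label{step}
H^*_{S^1}(A_{t_+},A_{t_-})=\Cr^*(\ell)^\gamma,\quad\text{and $v$ acts as zero on this space.}
\end{equation}

If $\beta_g$ vanishes on both sides of $\ell$, then (\ref{step}) is the kernel of a surjection between quotients of $\F[v]$. It therefore lies in even degrees. For an arbitrary level $\ell$ of $g$, apply Lemma \ref{rare} to the progression of levels $j\ell$ with $j\equiv1\pmod{2qk}$. Together with Lemma \ref{GM}(2), it shows that $\Cr^*(\ell)^\gamma$ always lies in even degrees.

Below the first level, $H^*_{S^1}(A_t)=\F[v]/v^{\iota_0/2}$. By induction all the groups $H^*_{S^1}(A_t)$ lie in even degrees, and all the restriction maps between them are onto. By Lemma \ref{rare} there are arbitrarily large $t$ for which $H^*_{S^1}(A_t)$ is a quotient of $\F[v]$. The same is then true for all smaller $t$.

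Thus $H^*_{S^1}(A_t)=\F[v]/v^{m(t)}$ for some function $m(t)$. By (\ref{step}), $m(t)$ increases by exactly one at each visible level and is constant otherwise. Finally $2m(t)=I(F^g_t)$, so there are infinitely many visible levels by Lemma \ref{growth}.
\end{proof}

\subsection{The linearized return map}\label{return}

\begin{prop}\label{angles}
All the eigenvalues of $P^k$ lie on the unit circle. Its angles can be represented by real numbers $\epsilon_1,\dots,\epsilon_{n-1}$ such that
$$|\epsilon_r|<2\delta,\qquad\hat\mu(x)=2+2\sum_r\epsilon_r\in[2-2\delta,2].$$
\end{prop}

\begin{proof}
By (\ref{split}), the degree of $\Cr^*(\ell_j)^\gamma$ is $\iota(\ell_j)+\nu_j$, for an integer $0\leq\nu_j\leq2n-2$ such that $C^{\nu_j}(\psi_{\ell_j})\neq0$. Proposition \ref{perfprop} and Lemma \ref{index} give
\begin{equation}\label{key}
\sigma(P^{\ell_j})+\nu_j=2j+2\delta-\ell_j\Delta .
\end{equation}
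The left hand side is non-negative and bounded. Hence $\Delta=\lim2j/\ell_j$ is positive, and $k\Delta/2$ is the density of the visible levels among the levels of $g$. In particular $k\Delta\leq2$.

\smallskip
\textit{The first visible level.} For $j=0$, (\ref{key}) gives $\sigma(P^{\ell_0})+\nu_0<2\delta<1$. It follows that $\hyp(P)=0$, that $e(P^{\ell_0})=0$, and that $\nu_0=0$, so $\psi_{\ell_0}$ has a local minimum. Moreover the numbers $\eta_r=\{-\ell_0\theta_r\}$ satisfy $\sum\eta_r<\delta$.

\smallskip
\textit{Most levels are visible.} Call a positive integer $\ell$ \textit{regular} if every eigenvalue $\lambda$ of $P$ with $\lambda^\ell=1$ also satisfies $\lambda^{\ell_0}=1$. The integer $1$ is regular. For regular $\ell$ we have $e(P^\ell)=0$, so $\iota(\ell)$ is even by Lemma \ref{index}.

Let $\ell$ be regular and put $d=\gcd(\ell,\ell_0)$. Then $\ker(P^\ell-1)=\ker(P^d-1)$. Applying (\ref{restrict}) twice, we see that $\psi_d$, and hence $\psi_\ell$, has a local minimum. The space $N^-$ at level $\ell$ has even dimension. So does the fixed space of $\gamma$ in $N^-$, since it is the negative space at level $1$. Therefore the $(-1)$-eigenspace of $\gamma$ has even dimension, and $\gamma$ preserves the orientation of $N^-$. By (\ref{split}), every regular level of $g$ is visible.

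If $\ell$ is not regular, there is an $r$ such that $\eta_r\neq0$ and $\theta_r$ is rational with denominator $d_r$ dividing $\ell$. In this case $\eta_r\geq1/d_r$. The levels of $g$ are prime to $k$, so the multiples of $d_r$ have density $0$ or $1/d_r$ among them. The levels of $g$ that are not regular thus have density at most $\sum\eta_r<\delta$. We conclude that
$$2-2\delta\leq k\Delta\leq2 .$$

\smallskip
\textit{The second visible level.} For $j=1$, (\ref{key}) gives $\ell_1\Delta\leq2+2\delta$. Hence $\ell_1\leq k(1+\delta)/(1-\delta)<2k$, which forces $\ell_1=\ell_0+k$. It also gives $\sigma(P^{\ell_1})<2+2\delta-k\Delta\leq4\delta$. So the numbers $\eta'_r=\{-\ell_1\theta_r\}$ satisfy $\sum\eta'_r<2\delta$.

Put $\epsilon_r=\eta_r-\eta_r'$. Then $\epsilon_r\equiv k\theta_r\pmod1$, $|\epsilon_r|<2\delta$ and $|\sum\epsilon_r|<2\delta$. The number $\hat\mu(x)-2-2\sum\epsilon_r$ is an even integer of absolute value less than $6\delta<2$, so it is zero.
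\end{proof}

\subsection{Proofs of the theorems}\label{end}

From the previous subsections we retain only Proposition \ref{angles}, which is a statement about the linearized flow. We combine it with known results on the symplectic homology of $W=\{H\leq1\}$, with rational coefficients. Let $x^j$ be the $j$-th iterate of $x$. Denote by $SH_*(x^j)$ its local symplectic homology, and by $HF_*(x^j)$ the local Floer homology of its return map. Both are graded by the Conley--Zehnder index of $x^j$. We will use the following facts.

\begin{enumerate}
\item[(a)] Below the smallest action, the filtered symplectic homology of $W$ is $\Q$ in degree $n$. The full symplectic homology of $W$ is zero. Crossing the action of $x^j$ gives a long exact sequence whose third term is $SH_*(x^j)$. See \cite{GG2,CGG}.
\item[(b)] We have $SH_d(x)=HF_d(x)\oplus HF_{d-1}(x)$. If $HF_d(x^j)$ and $HF_{d-1}(x^j)$ vanish, then so does $SH_d(x^j)$. See \cite{McL}.
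\item[(c)] The group $HF_d(x^j)$ vanishes unless $|d-j\hat\mu(x)|\leq n-1$. Suppose that no eigenvalue $\lambda\neq1$ of the return map of $x$ satisfies $\lambda^j=1$. Then $HF_*(x^j)$ is $HF_*(x)$ shifted up by $\mu_-(x^j)-\mu_-(x)$. See \cite[Theorem 1.1 and its proof]{GG1}.
\item[(d)] An isolated simple orbit $x$ with $HF_{\hat\mu(x)+n-1}(x)\neq0$ is called a symplectically degenerate maximum. A star-shaped hypersurface with such an orbit has infinitely many closed characteristics. See \cite[Theorem 1]{GHHM} and \cite{GG2}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{hyper}]
Suppose, as above, that $x$ is the only closed characteristic. Let $d$ be the lowest degree in which $HF_*(x)\neq0$, with $d=\infty$ if this group vanishes.

If $2\leq j\leq\frac1{2\delta}$, then $j|\epsilon_r|<1$ for all $r$, so the second part of (c) applies. By (\ref{CZ}) and Proposition \ref{angles} the shift is
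$$(j-1)\hat\mu(x)+2\sum_r\big(\{-j\epsilon_r\}-\{-\epsilon_r\}\big)=(j-1)\Big(\hat\mu(x)-2\sum_r\epsilon_r\Big)=2(j-1).$$
If $j>\frac1{2\delta}$, then $j\hat\mu(x)>\frac1\delta-1\geq2n$. By (c), $HF_*(x^j)$ then lies in degrees greater than $n+1$. In view of (b), for every $j\geq2$ the group $SH_*(x^j)$ lies in degrees at least $\min(d+2,n+2)$.

If $d\geq n+2$, no iterate has local homology in degree $n+1$. The class of degree $n$ in (a) then never dies, which is impossible. If $d\leq n$, a non-zero class in $SH_d(x)$ gives a non-zero class in filtered homology, because there is nothing in degree $d-1$ below it. No later iterate has local homology in degree $d+1$. So this class never dies, which is again impossible.

Hence $d=n+1$. By (c) we get $\hat\mu(x)\geq2$, and so $\hat\mu(x)=2$ by Proposition \ref{angles}. Thus $x$ is a symplectically degenerate maximum, and (d) contradicts the uniqueness of $x$.
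\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A contact form on $L$ corresponds to a $\Z_k$-invariant star-shaped hypersurface $\Sigma$. By Lemma \ref{growth}, applied to a generator of $\Z_k$, some closed characteristic of $\Sigma$ is invariant under the whole group. By Theorem \ref{hyper} there is another closed characteristic. The two project to different simple closed orbits in $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{most}]
In case (1) the given generator has age $(m_1+\dots+m_n)/k$.

For (2), choose a smooth function $\chi\geq0$ of mean $1$ on $\R^n/\Z^n$, supported in the set where all $\alpha_j>0$ and $\sum\alpha_j<\frac1{2n+1}$. Choose $R_n$ so that the absolute values of the Fourier coefficients $\hat\chi(b)$ with $\max|b_j|>R_n$ add up to less than $1$. The average of $\chi$ over the subgroup generated by $(m_1/k,\dots,m_n/k)$ is the sum of the $\hat\chi(b)$ over all $b$ with $\sum b_jm_j\equiv0\pmod k$. Under condition (2) this average is positive. So the subgroup meets the support of $\chi$, and Theorem \ref{main} applies.

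Finally, if $k>R_n$ is prime, each of the finitely many relations in (2) is satisfied by at most a fraction $1/(k-1)$ of the weight vectors.
\end{proof}

\begin{thebibliography}{GHHM}

\bibitem[AGKM]{AGKM} M. Abreu, J. Gutt, J. Kang and L. Macarini, Two closed orbits for non-degenerate Reeb flows, \textit{Math. Proc. Cambridge Philos. Soc.} 170 (2021).

\bibitem[ALM]{ALM} M. Abreu, H. Liu and L. Macarini, Symmetric periodic Reeb orbits on the sphere, arXiv:2211.16470.

\bibitem[AM]{AM} M. Abreu and L. Macarini, Multiplicity of closed Reeb orbits on contact manifolds with periodic equivariant symplectic homology, arXiv:2607.01219.

\bibitem[Al]{Al} S. Allais, On the Hofer--Zehnder conjecture on $\C P^d$ via generating functions (with an appendix by E. Shelukhin), arXiv:2010.14172.

\bibitem[BLMR]{BLMR} H. Berestycki, J.-M. Lasry, G. Mancini and B. Ruf, Existence of multiple periodic orbits on star-shaped Hamiltonian surfaces, \textit{Comm. Pure Appl. Math.} 38 (1985).

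\bibitem[Br]{Br} G. Bredon, \textit{Introduction to Compact Transformation Groups}, Academic Press, 1972.

\bibitem[Ch]{Ch} K.-C. Chang, \textit{Infinite Dimensional Morse Theory and Multiple Solution Problems}, Birkh\"auser, 1993.

\bibitem[CGG]{CGG} E. \c{C}ineli, V. Ginzburg and B. G\"urel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures, arXiv:2410.13093.

\bibitem[CH]{CH} D. Cristofaro-Gardiner and M. Hutchings, From one Reeb orbit to two, \textit{J. Differential Geom.} 102 (2016).

\bibitem[DLLW]{DLLW} H. Duan, H. Liu, Y. Long and W. Wang, Non-hyperbolic closed characteristics on non-degenerate star-shaped hypersurfaces in $\R^{2n}$, \textit{Acta Math. Sin. (Engl. Ser.)} 34 (2018).

\bibitem[EH]{EH} I. Ekeland and H. Hofer, Convex Hamiltonian energy surfaces and their periodic trajectories, \textit{Comm. Math. Phys.} 113 (1987).

\bibitem[EKP]{EKP} Y. Eliashberg, S. S. Kim and L. Polterovich, Geometry of contact transformations and domains: orderability versus squeezing, \textit{Geom. Topol.} 10 (2006).

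\bibitem[EP]{EP} Y. Eliashberg and L. Polterovich, Partially ordered groups and geometry of contact transformations, \textit{Geom. Funct. Anal.} 10 (2000).

\bibitem[GG1]{GG1} V. Ginzburg and B. G\"urel, Local Floer homology and the action gap, \textit{J. Symplectic Geom.} 8 (2010).

\bibitem[GG2]{GG2} V. Ginzburg and B. G\"urel, Lusternik--Schnirelmann theory and closed Reeb orbits, \textit{Math. Z.} 295 (2020).

\bibitem[GHHM]{GHHM} V. Ginzburg, D. Hein, U. Hryniewicz and L. Macarini, Closed Reeb orbits on the sphere and symplectically degenerate maxima, \textit{Acta Math. Vietnam.} 38 (2013).

\bibitem[Gi]{Gi} A. Givental, Nonlinear generalization of the Maslov index, in \textit{Theory of Singularities and its Applications}, Adv. Soviet Math. 1, Amer. Math. Soc., 1990.

\bibitem[GKPS]{GKPS} G. Granja, Y. Karshon, M. Pabiniak and S. Sandon, Givental's non-linear Maslov index on lens spaces, \textit{Int. Math. Res. Not.} (2021).

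\bibitem[GM]{GM} D. Gromoll and W. Meyer, On differentiable functions with isolated critical points, \textit{Topology} 8 (1969); Periodic geodesics on compact Riemannian manifolds, \textit{J. Differential Geom.} 3 (1969).

\bibitem[KS]{KS} A. Kislev and E. Shelukhin, Bounds on spectral norms and barcodes, \textit{Geom. Topol.} 25 (2021).

\bibitem[LLZ]{LLZ} C. Liu, Y. Long and C. Zhu, Multiplicity of closed characteristics on symmetric convex hypersurfaces in $\R^{2n}$, \textit{Math. Ann.} 323 (2002).

\bibitem[L]{L} Y. Long, \textit{Index Theory for Symplectic Paths with Applications}, Birkh\"auser, 2002.

\bibitem[McL]{McL} M. McLean, Local Floer homology and infinitely many simple Reeb orbits, \textit{Algebr. Geom. Topol.} 12 (2012).

\bibitem[Mi]{Mi} I. Milin, \textit{Orderability of contactomorphism groups of lens spaces}, PhD thesis, Stanford University, 2008.

\bibitem[R]{R} P. Rabinowitz, Periodic solutions of Hamiltonian systems, \textit{Comm. Pure Appl. Math.} 31 (1978).

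\bibitem[S]{S} S. Sandon, Equivariant homology for generating functions and orderability of lens spaces, \textit{J. Symplectic Geom.} 9 (2011).

\bibitem[Sh]{Sh} E. Shelukhin, On the Hofer--Zehnder conjecture, \textit{Ann. of Math.} 195 (2022).

\bibitem[V]{V} C. Viterbo, Equivariant Morse theory for starshaped Hamiltonian systems, \textit{Trans. Amer. Math. Soc.} 311 (1989).

\end{thebibliography}

\end{document}
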